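\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\sm}{\sqrt\mu}
\newcommand{\PP}{\mathbf P}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Navier--Stokes--Fourier limit of the Landau equation]{The Navier--Stokes--Fourier limit of the Landau equation in a bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Landau equation with Coulomb potential in a bounded domain whose diffusely reflecting wall may slide and be unevenly heated. We prove that every smooth solution of the incompressible Navier--Stokes--Fourier system with no-slip boundary condition, however large, is a limit of Landau solutions as the Knudsen number $\e$ tends to zero. The error is $O(\sqrt\e)$ in $L^2$, and the kinetic data may be discontinuous. The proof has two steps. An $L^2$ estimate shows that the macroscopic fields lie in $H^1$ up to an error of order $\e$. De Giorgi's method, applied up to the wall at the scale of the mean free path, then turns it into an $L^\infty$ estimate.
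\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded connected $C^3$ domain with outer normal $n$. In the diffusive scaling, the Landau equation for the distribution $F(t,x,v)$ reads
\begin{equation}\label{landau}
YF=\e^{-1}Q(F,F),\qquad Y:=\e\partial_t+v\cdot\nabla_x,\qquad Q(G,F):=\nabla_v\cdot\{\sigma_G\nabla_vF-\beta_GF\},
\end{equation}
where $0<\e\le1$ is the Knudsen number and
\[
\sigma_G=\phi*G,\qquad \beta_G=\nabla_v\cdot\sigma_G,\qquad \phi(z)=|z|^{-1}\big(I-|z|^{-2}z\otimes z\big).
\]
Put $\gamma=\partial\Omega\times\R^3$ and $\gamma_\pm=\{(x,v)\in\gamma:\pm v\cdot n>0\}$. The wall has velocity $\e u_w(t,x)$, with $u_w\cdot n=0$, and temperature $1+\e\theta_w(t,x)$. It reflects diffusely:
\begin{equation}\label{wall}
F|_{\gamma_-}=M_w\int_{v'\cdot n>0}F(v')(v'\cdot n)\,dv',\qquad
M_w=\frac1{2\pi(1+\e\theta_w)^2}\exp\Big(-\frac{|v-\e u_w|^2}{2(1+\e\theta_w)}\Big).
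\end{equation}
Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $F=\mu+\e\sm f$. Then \eqref{landau}, \eqref{wall} become
\begin{gather}
Yf+\e^{-1}Lf=\Gamma(f,f),\qquad f(0)=f_0,\label{eq}\\
f|_{\gamma_-}=(\sm+\e\omega_\e)Jf+\omega_\e,\label{bc}
\end{gather}
where
\begin{gather*}
\Gamma(g,f)=\mu^{-1/2}Q(\sm g,\sm f),\qquad Lf=-\Gamma(\sm,f)-\Gamma(f,\sm),\\
Jf=\sqrt{2\pi}\int_{v\cdot n>0}f\sm\,(v\cdot n)\,dv,\qquad \omega_\e=\frac{(2\pi)^{-1/2}M_w-\mu}{\e\sm}.
\end{gather*}
We write $\PP$ for the $L^2_v$ projection onto $\cN=\operatorname{span}\{\sm,v\sm,|v|^2\sm\}$, and $f^\perp=f-\PP f$. With $\sigma=\sigma_\mu$ and $\jv=(1+|v|^2)^{1/2}$, define
\[
|f|_\sigma^2=\int_{\R^3}\big(\sigma\nabla_vf\cdot\nabla_vf+\jv^{-1}f^2\big)dv,\qquad |f|_w=|\jv^{-2}f|_2 .
\]
Let $H_\sigma$ be the completion of $C_c^\infty(\R^3)$ for $|\cdot|_\sigma$, and let $|\cdot|_*$ be the dual norm. The pairings in $v$ and in $(x,v)$ are $\langle\cdot,\cdot\rangle$ and $(\cdot,\cdot)$. The norms $\|f\|_2$, $\|f\|_\sigma$, $\|f\|_*$ are the $L^2(\Omega)$ norms of $|f|_2$, $|f|_\sigma$, $|f|_*$, and $\|f\|_{p,w}$ is the $L^p(\Omega)$ norm of $|f|_w$. On the boundary, $|\cdot|_\gamma$ and $|\cdot|_{\gamma_\pm}$ are $L^2$ norms for the measure $|v\cdot n|\,dSdv$, and $|\cdot|_{\partial\Omega}$ is the norm of $L^2(\partial\Omega)$.

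Next we describe the limit. Set
\[
\sA=\big(v\otimes v-\tfrac13|v|^2I\big)\sm,\qquad \sB=\tfrac12(|v|^2-5)v\sm,
\]
and let $\hat\sA,\hat\sB$ be the solutions of $L\hat\sA=\sA$, $L\hat\sB=\sB$ with components in $H_\sigma$ orthogonal to $\cN$. The viscosity and the heat diffusivity are $\nu=\frac1{10}\langle\hat\sA_{ij},\sA_{ij}\rangle$ and $\kappa=\frac2{15}\langle\hat\sB_i,\sB_i\rangle$. With $\bar\theta(t)$ the mean of $\theta$ over $\Omega$, the fluid system is
\begin{equation}\label{nsf}
\begin{gathered}
\partial_tu+u\cdot\nabla u+\nabla\mathfrak p=\nu\Delta u,\qquad \nabla\cdot u=0,\\
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta+\tfrac25\bar\theta'(t),\qquad (u,\theta)|_{\partial\Omega}=(u_w,\theta_w).
\end{gathered}
\end{equation}
Throughout the paper we fix $0<T\le\infty$ and a solution of \eqref{nsf} on $[0,T)$ such that
\begin{equation}\label{smooth}
N(t):=\sum_{j\le2}\|\partial_t^j(u,\theta,\mathfrak p)(t)\|_{C^3(\overline\Omega)}\in L^2(0,T)\cap L^\infty(0,T).
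\end{equation}
If $T<\infty$, any solution that is smooth on $[0,T]\times\overline\Omega$ qualifies. We set
\[
f_1=\big(\rho+u\cdot v+\tfrac12\theta(|v|^2-3)\big)\sm,\qquad \rho=\bar\theta-\theta .
\]
Unless stated otherwise, constants, including those in $\lesssim$ and $\simeq$, depend only on $\Omega$ and $N_*:=\|N\|_{L^2}+\|N\|_{L^\infty}$, and $\e$ is small in terms of these.

\begin{definition}\label{weak}
For $T'<\infty$, let $X_{T'}$ be the space of $f\in C([0,T'];L^2_{x,v})\cap L^2((0,T')\times\Omega;H_\sigma)$ whose boundary trace (see Lemma \ref{green}) satisfies $\int_0^{T'}|f|_\gamma^2dt<\infty$. A \emph{weak solution} of any of the problems below is a function that lies in $X_{T'}$ for all $T'<T$, solves the equation in distributions, and has the prescribed initial and incoming traces. For the nonlinear problem we also require $f$ to be bounded.
\end{definition}

\begin{theorem}[Main result]\label{main}
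Assume \eqref{smooth}. There are $\delta_*,\e_*,C>0$, depending only on $\Omega$ and $N_*$, with the following property. Let $0<\e\le\e_*$, $0<\delta\le\delta_*$, and suppose that
\begin{equation}\label{data}
(f_0,\sm)=0,\qquad \|f_0-f_1(0)\|_2\le\delta\sqrt\e,\qquad \e\|f_0\|_\infty\le\delta .
\end{equation}
\begin{enumerate}
\item Problem \eqref{eq}, \eqref{bc} has a weak solution $f$ on $[0,T)$, and
\begin{equation}\label{rate}
\sup_{t<T}\|f(t)-f_1(t)\|_2\le C\sqrt\e,\qquad \sup_{t<T}\e\|f(t)\|_\infty\le C(\delta+\e^{1/4}).
\end{equation}
\item The laws of Newton and Fourier hold in the limit: in $L^2((0,T)\times\Omega)$,
\begin{equation}\label{laws}
\begin{aligned}
\big\|\e^{-1}\langle f,\sA\rangle-u\otimes u+\tfrac13|u|^2I+\nu(\nabla u+\nabla u^T)\big\|&\le C\sqrt\e,\\
\big\|\e^{-1}\langle f,\sB\rangle-\tfrac52(\theta u-\kappa\nabla\theta)\big\|&\le C\sqrt\e .
\end{aligned}
\end{equation}
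\item If $\mu+\e\sm f_0\ge0$, then $F=\mu+\e\sm f\ge0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The fluid solution and the wall data need not be small, and $\Omega$ need not be convex. The local Maxwellian with density $1+\e\rho(0)$, velocity $\e u(0)$ and temperature $1+\e\theta(0)$ satisfies \eqref{data}. One may add to it any perturbation $\sm h$ of zero mass, with $h$ small in $L^2\cap L^\infty$ as a function of $(x/\e,v)$. No derivative and no compatibility condition is required of $f_0$. On the other hand, \eqref{data} excludes acoustic waves of order one, and we do not prove uniqueness at the kinetic level. The proof does show that every weak solution with $\e\|f\|_\infty\le\delta_0$, where $\delta_0$ is the constant of Lemma \ref{split}, satisfies (1)--(3).
\end{remark}

The derivation of the incompressible equations from the Landau equation is well developed on the torus and in the whole space \cite{Guo06,CRT,CGT}; in \cite{CGT} the fluid data may be large. These proofs use Sobolev regularity in $x$, which a diffusely reflecting wall destroys near the grazing set. In bounded domains the Landau equation has been solved near equilibrium at a \emph{fixed} Knudsen number: see \cite{GHJO} for specular reflection, \cite{CM} for Maxwell reflection, and the recent works \cite{OW26,KS} for in-flow and diffuse reflection. The smallness required there is not quantified in $\e$. Fluid limits with walls are known for the Boltzmann equation with angular cutoff, for renormalized solutions \cite{MS,JM} and for strong solutions with small fluid data \cite{EGKM18,OW23}. The pointwise bounds in the latter works come from integration along characteristics, which is not available for a diffusion operator. To our knowledge, Theorem \ref{main} is the first fluid limit for the Landau equation with a diffusely reflecting wall.

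The term $\frac25\bar\theta'$ in \eqref{nsf} arises because mass is conserved while heat crosses the wall, so that $\rho+\theta$ varies in time. Bella, Feireisl and Oschmann \cite{BFO} found the same effect in the low Mach number limit of compressible fluids.

Our approach rests on the idea of Kim, Guo and Hwang \cite{KGH}: the Landau equation can be handled without derivatives if the coefficients are small in $L^\infty$, and this smallness can be recovered from $L^2$ estimates by De Giorgi's method. We make both steps uniform in $\e$. The $L^2$ step is measured in the norm
\[
\|R\|_Z^2=\inf\big\{\|R^\flat\|_{H^1(\Omega;\cN)}^2+\e^{-2}\|R^\sharp\|_\sigma^2:\ R=R^\flat+R^\sharp\big\}.
\]
Define the operator linearized at the fluid solution, and the energy,
\begin{gather*}
\cL R=YR+\e^{-1}LR-\Gamma(f_1,R)-\Gamma(R,f_1),\\
\cE_t(R)=\sup_{s\le t}\|R(s)\|_2^2+\int_0^t\big(\|R\|_Z^2+|JR|_{\partial\Omega}^2\big)ds .
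\end{gather*}
We say that a function $q$ on $\gamma_-$ has \emph{zero flux} if $\int_{v\cdot n<0}q\sm\,(v\cdot n)\,dv=0$ a.e.

\begin{theorem}\label{L2}
Let $R$ be a weak solution of $\cL R=S$, $R|_{\gamma_-}=\sm JR+q$. Suppose that $q$ has zero flux and that $(R(0),\sm)=(S(t),\sm)=0$ for a.e.\ $t$. Then for $t<T$,
\[
\cE_t(R)\lesssim\|R(0)\|_2^2+\int_0^t\mathfrak d^2ds,\qquad \mathfrak d:=\|S^\perp\|_*+\e^{-1}\|\PP S\|_2+\e^{-1/2}|q|_{\gamma_-}.
\]
\end{theorem}

The proof uses the test functions of Esposito, Guo, Kim and Marra \cite{EGKM13}. We replace their Poisson problems by resolvents at scale $\e$, in the spirit of \cite{DMS}, and this is what gains a derivative. The second step bounds $f$ by its averages over one mean free path,
\[
\Lambda_t(f)=\sup_{s\le t,\ x_0\in\R^3}\Big(\e^{-3}\int_{\Omega\cap B_\e(x_0)}|f(s,x,\cdot)|_w^2\,dx\Big)^{1/2}.
\]

\begin{theorem}\label{Linf}
Let $\e\|g\|_\infty\le\delta_0$ and $f_0\in L^2\cap L^\infty$. Then
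\begin{equation}\label{lin}
Yf+\e^{-1}Lf=\Gamma(g,f),\qquad f(0)=f_0,
\end{equation}
with the boundary condition \eqref{bc} has a unique weak solution, and
\[
\|f(t)\|_\infty\lesssim1+\|f_0\|_\infty+\Lambda_t(f)\qquad(t<T).
\]
\end{theorem}

The proof combines the local bound of \cite{PP,GIMV,GM}, the extension of subsolutions by zero across the wall (cf.\ \cite{Si,Zhu,KS}), and the splitting of $Jf$ into grazing and non-grazing parts used in \cite{Guo10}.

By Theorem \ref{Linf}, an $L^2$ error $\delta\sqrt\e$ keeps $\e f$ of size $\delta$. Unfortunately the Hilbert expansion misses the boundary condition by $O(\e)$, and Theorem \ref{L2} then gives an error $C\sqrt\e$ with $C$ large. We remove this error with a corrector that solves a linear problem. The corrector can be differentiated in time, which shows that it does not concentrate. Unlike in \cite{EGKM18}, the nonlinear equation is never differentiated, and we need no solution of a half-space problem.

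\section{Basic estimates}

Let $P_v$ be the projection of $\R^3$ onto the direction of $v$.

\begin{lemma}[Lemmas 3 and 5 in \cite{Guo02}]\label{guo}
We have
\[
\xi\cdot\sigma\xi\simeq\jv^{-3}|P_v\xi|^2+\jv^{-1}|(I-P_v)\xi|^2 .
\]
The operator $L$ is symmetric, its kernel is $\cN$, and $\langle Lf,f\rangle\gtrsim|f^\perp|_\sigma^2$.
\end{lemma}

We also use that $L$ commutes with orthogonal changes of $v$, and that the conservation laws give $\PP(\Gamma(g,f)+\Gamma(f,g))=0$. Estimates of the following kind are well known \cite{Guo02,KGH}; we prove the form that we need.

\begin{lemma}\label{tri}
We have $\sigma_{\sm|g|}\lesssim|g|_w\,\sigma$ as matrices, and $|\Gamma(g,f)|_*\lesssim|g|_w|f|_\sigma$.
\end{lemma}

\begin{proof}
Since $\phi\ge0$ and $\phi(v-v')v=\phi(v-v')v'$,
\[
\xi\cdot\phi(v-v')\xi\lesssim|v-v'|^{-1}\langle v'\rangle^2\big(\jv^{-2}|P_v\xi|^2+|(I-P_v)\xi|^2\big).
\]
By Cauchy--Schwarz, $\int|v-v'|^{-1}\langle v'\rangle^2(\sm|g|)(v')\,dv'\lesssim\jv^{-1}|g|_w$. This gives the first claim. For the second, write
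\[
\langle\Gamma(g,f),h\rangle=-\int\big\{\sigma_{\sm g}(\nabla f-\tfrac v2f)-\beta_{\sm g}f\big\}\cdot(\nabla h+\tfrac v2h)\,dv .
\]
The part with $\sigma_{\sm g}$ is controlled by the first claim, because $v\cdot\sigma v\lesssim\jv^{-1}$. The kernel of $\beta$ is $-2z/|z|^3$. Split $\beta_{\sm g}=\beta'+\beta''$ according to $|z|>1$ or $|z|\le1$. Then $|\beta'|\lesssim\jv^{-2}|g|_w$, and Young's inequality gives $|\jv^3\beta''|_3\lesssim|g|_w$. We conclude by H\"older's inequality, since
\[
|\jv^{-1/2}f|_2+|\jv^{-3/2}f|_6\lesssim|f|_\sigma,\qquad |\jv^{-3/2}(\nabla h+\tfrac v2h)|_2\lesssim|h|_\sigma.\qedhere
\]
\end{proof}

In particular $L:H_\sigma\to H_\sigma^*$ is bounded, and $\hat\sA,\hat\sB$ exist by the Lax--Milgram theorem.

\begin{lemma}\label{split}
There are absolute constants $\delta_0,M>0$ such that the following holds. If $\e\|g\|_\infty\le\delta_0$ and $G=\mu+\e\sm g$, then $-Lf+\e\Gamma(g,f)=\bar A_gf+\bar Kf$, where
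\[
\bar A_gf=\nabla_v\cdot(\sigma_G\nabla_vf)-d_g\cdot\nabla_vf-\lambda_gf,\qquad \bar Kf=\Gamma(f,\sm)+M\mu^{1/4}f,
\]
and
\begin{gather}
\sigma_G\simeq\sigma,\qquad |d_g\cdot\xi|^2\lesssim\jv^{-1}\xi\cdot\sigma\xi,\qquad \lambda_g\simeq\jv^{-1},\label{coef}\\
|\bar Kf|\lesssim\mu^{1/4}\big(|f|+|v|^{-1}*(\sm|f|)\big).\label{K}
\end{gather}
The bound \eqref{K} also holds for $\Gamma(f,k)$ if $k\in\cN$ and $|k|_2\le1$.
\end{lemma}

\begin{proof}
As $\nabla_v\cdot\beta_G=-8\pi G$, a direct computation gives
\begin{equation}\label{local}
\Gamma(\sm+\e g,f)=\bar A_gf+M\mu^{1/4}f,
\end{equation}
with $d_g=\sigma_Gv+\beta_G$ and $\lambda_g=\frac12\tr\sigma_G-\frac14v\cdot\sigma_Gv-8\pi G+M\mu^{1/4}$. For $g=0$ we have $d_0=0$. Both $\tr\sigma$ and $v\cdot\sigma v=\int v'\cdot\phi(v-v')v'\mu(v')dv'$ are asymptotic to $2/|v|$ as $|v|\to\infty$. Hence $\lambda_0\simeq\jv^{-1}$ for large $M$. Lemma \ref{tri} and $|\beta_{\sm g}|\lesssim\jv^{-2}|g|_\infty$ now give \eqref{coef} for small $\delta_0$. The remaining claims follow from $Q(G,F)=\sigma_G:\nabla_v^2F+8\pi GF$.
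\end{proof}

\begin{lemma}\label{burnett}
The components of $\hat\sA$ and $\hat\sB$ belong to $L^2(\jv^3dv)$.
\end{lemma}

\begin{proof}
Such a component $h\in H_\sigma$ solves $-\bar A_0h=k+\bar Kh$, where $k$ is a component of $\sA$ or $\sB$. By \eqref{K}, the right side lies in $L^2(\jv^\ell dv)$ for all $\ell$. Test with $m^2h$, where $m=\min(\jv,\ell)^2$. Since $\nabla m$ is radial, $\sigma\nabla m\cdot\nabla m\lesssim\jv^{-1}$. Therefore $|mh|_\sigma^2\lesssim1+|h|_\sigma^2$ uniformly in $\ell$, and we let $\ell\to\infty$.
\end{proof}

\begin{lemma}\label{Z}
For $V\in L^2(\Omega;H_\sigma)$,
\begin{gather}
\|V\|_\sigma+\e^{-1}\|V^\perp\|_\sigma\lesssim\|V\|_Z,\label{Z1}\\
\|\Gamma(g,V)\|_*\lesssim\big(\|g\|_{3,w}+\e\|g\|_{\infty,w}\big)\|V\|_Z .\label{Z2}
\end{gather}
If $V$ depends on time, then $\Lambda_t(V)\lesssim\e^{-1/2}\sup_{s\le t}\|V(s)\|_Z$.
\end{lemma}

\begin{proof}
Write $V=V^\flat+V^\sharp$ with $\|V^\flat\|_{L^6(\Omega;\cN)}+\e^{-1}\|V^\sharp\|_\sigma\lesssim\|V\|_Z$, which is possible by the Sobolev inequality. Then use $V^\perp=(V^\sharp)^\perp$, Lemma \ref{tri} and H\"older's inequality in $x$.
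\end{proof}

\section{Maximum principle}

In this section $T'<T$ is fixed, $\e\|g\|_\infty\le\delta_0$, and constants may also depend on $\e$ and $T'$, but not on $g$. We use the following trace theorem.

\begin{lemma}[\cite{Mi}; Theorem 2.8 in \cite{CM}]\label{green}
Let $f\in L^2((0,T')\times\Omega;H^1_{\rm loc}(\R^3))$ satisfy $Yf\in L^2((0,T')\times\Omega;H^{-1}_{\rm loc}(\R^3))$. Then $f$ has a trace at each time and a trace on $(0,T')\times\gamma$. For $\psi\in C^2\cap W^{2,\infty}(\R)$ and $\varphi\in C^1_c([0,T']\times\overline\Omega\times\R^3)$,
\begin{equation}\label{G}
\e\big[(\psi(f),\varphi)\big]_0^t+\int_0^t\!\!\int_\gamma\psi(f)\varphi\,(v\cdot n)=\int_0^t\big\{(\psi(f),Y\varphi)+(Yf,\psi'(f)\varphi)\big\}.
\end{equation}
\end{lemma}

\begin{lemma}\label{inflow}
Let $f_0\in L^2$, $S\in L^2((0,T')\times\Omega;H_\sigma^*)$ and $\int_0^{T'}|q|_{\gamma_-}^2<\infty$. Then
\[
Yf=\e^{-1}\bar A_gf+S,\qquad f|_{\gamma_-}=q,\qquad f(0)=f_0
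\]
has a unique solution in $X_{T'}$, whose norm is bounded by those of the data. If $k\ge0$ is a constant with $f_0\le k$, $q\le k$ and $\e S\le k\lambda_g$, then $f\le k$ and $f|_{\gamma_+}\le k$.
\end{lemma}

\begin{proof}
By \eqref{coef}, $-\bar A_g$ is bounded on $H_\sigma$ and $-\langle\bar A_gf,f\rangle\ge c|f|_\sigma^2-C|f|_2^2$. Lions' variational theorem, with test functions that vanish near $t=T'$ and near $\gamma\setminus\gamma_-$, gives a solution in $L^2((0,T')\times\Omega;H_\sigma\cap L^2)$ with the prescribed data.

In \eqref{G} take $\varphi=\chi(v/m)^2$ for a cutoff $\chi$, and let $\psi$ increase to $r^2$ with $\psi''$ uniformly bounded. Then let $m\to\infty$, using $\chi(v/m)^2f\to f$ in $H_\sigma$. By monotone convergence the outgoing trace is square integrable, and
\begin{equation}\label{energy}
\e\big[\|f\|_2^2\big]_0^t+\int_0^t\big(|f|_{\gamma_+}^2-|f|_{\gamma_-}^2\big)=2\int_0^t(Yf,f).
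\end{equation}
This yields continuity in $L^2$, the bound and uniqueness. The same approximation extends \eqref{G} to the linear, quadratic and convex $\psi$ used below.

For the last claim take $\psi(r)=(r-k)_+^2$. The function $h=(f-k)_+$ has zero initial and incoming data, and $\e(Yf,h)=(\bar A_gh,h)+(\e S-k\lambda_g,h)\le C\|h\|_2^2$. By Gronwall's inequality, $h$ and its outgoing trace vanish.
\end{proof}

\begin{lemma}\label{diffuse}
Let $f_0,S,q$ be as above and $|\varpi(t,x,v)|\le C\mu^{1/4}$. Let $\mathcal K=\mathcal K(t,x)$ be linear operators in $v$ with $|\jv\mathcal Kf|_2\le C|f|_2$. Then
\[
Yf=\e^{-1}(\bar A_gf+\mathcal Kf)+S,\qquad f|_{\gamma_-}=\varpi Jf+q,\qquad f(0)=f_0
\]
has a unique solution in $X_{T'}$, whose norm is bounded by those of the data. It is the limit in $X_{T'}$ of the sequence defined by $f^0=0$ and
\begin{equation}\label{iter}
Yf^{j+1}=\e^{-1}(\bar A_gf^{j+1}+\mathcal Kf^j)+S,\qquad f^{j+1}|_{\gamma_-}=\varpi Jf^j+q,\qquad f^{j+1}(0)=f_0 .
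\end{equation}
\end{lemma}

\begin{proof}
Let $h'$ and $h$ be the differences of two inputs and of the corresponding outputs in \eqref{iter}, both multiplied by $e^{-kt}$. Put $I(h)=\int_0^{T'}(\|h\|_2^2+|Jh|_{\partial\Omega}^2)dt$. For large $k$, \eqref{energy} gives
\begin{equation}\label{contr}
\sup_t\|h\|_2^2+\int_0^{T'}\big(k\|h\|_2^2+\|h\|_\sigma^2+|h|_{\gamma_+}^2\big)\le CI(h'),
\end{equation}
with $C$ independent of $k$. For $0<\eta<1$ let
\[
\gamma_+^\eta=\{(x,v)\in\gamma:\ v\cdot n\ge\eta,\ |v|\le1/\eta\}.
\]
Choose $\zeta\in C_c^1(\overline\Omega\times\R^3)$ equal to $1$ on $\gamma_+^\eta$ and to $0$ on $\gamma_-$. Using \eqref{G} with $\psi(r)=r^2$ and $\varphi=\zeta^2$, and dropping the terms of favorable sign, we obtain
\[
\int_0^{T'}|\zeta h|_{\gamma_+}^2\le C_\eta\int_0^{T'}\|h\|_2\big(\|h\|_2+\|h\|_\sigma+\|h'\|_2\big)\le C_\eta k^{-1/2}I(h').
\]
Moreover $|Jh|_{\partial\Omega}^2\lesssim|\zeta h|_{\gamma_+}^2+\eta|h|_{\gamma_+}^2$. Taking $\eta$ small and then $k$ large gives $I(h)\le\frac14I(h')$. Together with \eqref{contr}, this proves convergence, the bound and uniqueness.
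\end{proof}

\section{$L^2$ estimate}

For functions of $x$ alone, $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\Omega)$. Put $\|\zeta\|_{1,\e}^2=\|\zeta\|^2+\e^2\|\nabla\zeta\|^2$. The trace inequality $|\zeta|_{\partial\Omega}^2\lesssim\|\zeta\|\|\zeta\|_{H^1}$ gives
\begin{equation}\label{trace}
\e^{1/2}|\zeta|_{\partial\Omega}\lesssim\|\zeta\|_{1,\e}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{L2}]
In Steps 1--5 we treat the equation $YR+\e^{-1}LR=S$. Write $r=R-\sm JR$ on $\gamma$, so that $r=q$ on $\gamma_-$, and set
\[
D=\e^{-1}\|R^\perp\|_\sigma+\e^{-1/2}|r|_\gamma+\mathfrak d,\qquad E=\sup_{s\le t}\|R(s)\|_2^2 .
\]

\emph{Step 1. Energy.} On $\gamma_+$, $\sm JR$ is the orthogonal projection of $R$ onto $\sm$. As $q$ has zero flux, $|R|_{\gamma_+}^2-|R|_{\gamma_-}^2=|r|_{\gamma_+}^2-|q|_{\gamma_-}^2$. By \eqref{Z1}, $\e^{-1}|(S,R)|\lesssim\mathfrak d\|R\|_Z$. Hence \eqref{energy} and Lemma \ref{guo} give
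\begin{equation}\label{step1}
E+\int_0^tD^2\lesssim\|R(0)\|_2^2+\int_0^t\big(\mathfrak d^2+\mathfrak d\|R\|_Z\big).
\end{equation}

\emph{Step 2. Resolvents.} Write $\PP R=(a+b\cdot v+\frac c2(|v|^2-3))\sm$ and $p=a+c$. Let $\Delta^*=\Delta+\frac13\nabla\operatorname{div}$. At each time define $p^\flat,b^\flat,c^\flat\in H^2(\Omega)$ by
\[
p^\flat-\e^2\Delta p^\flat=p,\qquad b^\flat-\e^2\Delta^*b^\flat=b,\qquad c^\flat-\e^2\Delta c^\flat=c,
\]
with $\partial_np^\flat=0$, $b^\flat=0$ and $c^\flat=0$ on $\partial\Omega$. Set
\[
[p]^2=-(p,\Delta p^\flat),\qquad [b]^2=-(b,\Delta^*b^\flat),\qquad [c]^2=-(c,\Delta c^\flat).
\]
Integration by parts shows that $[p]^2=\|\nabla p^\flat\|^2+\e^2\|\Delta p^\flat\|^2$, and similarly for $c$ and $b$, with the extra term $\frac13\|\nabla\cdot b^\flat\|^2$ in the last case. By $H^2$ regularity for the Laplace and Lam\'e operators,
\begin{equation}\label{res}
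\|\nabla m^\flat\|_{1,\e}+\e^{-1}\|m-m^\flat\|\lesssim[m]\qquad\text{for }m=p,b,c .
\end{equation}
Splitting $m=m^\flat+(m-m^\flat)$ and integrating by parts in the first piece, we find
\begin{equation}\label{dual}
|(b,\nabla\zeta)|\lesssim[b]\|\zeta\|_{1,\e}\quad(\zeta\in H^1),\qquad |(p,\nabla\cdot\zeta)|\lesssim[p]\|\zeta\|_{1,\e}\quad(\zeta\in H_0^1).
\end{equation}

\emph{Step 3. Time derivatives.} Let $\Psi$ be a finite sum of products of a function in $H^1_{t,x}$ and a Schwartz function of $v$. By \eqref{G} and density,
\begin{equation}\label{test}
\e\frac d{dt}(R,\Psi)=\e(R,\partial_t\Psi)+(R,v\cdot\nabla_x\Psi)-\int_\gamma R\Psi\,(v\cdot n)-\e^{-1}(LR,\Psi)+(S,\Psi).
\end{equation}
The choice $\Psi=\sm$ shows that $\int_\Omega a\,dx=0$ at all times. Let $\Theta=\langle R,\sA\rangle$ and $\Xi=\langle R,\sB\rangle$, so that $\|\Theta\|+\|\Xi\|\lesssim\e D$. Taking $\Psi=\frac13\zeta|v|^2\sm$, $\zeta\cdot v\sm$ and $\frac13\zeta(|v|^2-3)\sm$ with $\zeta=\zeta(x)$, we obtain
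\begin{align*}
\e\tfrac d{dt}(p,\zeta)&=(\tfrac53b+\tfrac23\Xi,\nabla\zeta)-\int_\gamma r\Psi\,(v\cdot n)+(S,\Psi),&&\zeta\in H^1,\\
\e\tfrac d{dt}(b,\zeta)&=(p,\nabla\cdot\zeta)+(\Theta,\nabla\zeta)+(S,\Psi),&&\zeta\in H_0^1,\\
\e\tfrac d{dt}(c,\zeta)&=\tfrac23(b+\Xi,\nabla\zeta)+(S,\Psi),&&\zeta\in H_0^1.
\end{align*}
In the first line $\sm JR$ does not contribute, since $|v|^2\mu\,(v\cdot n)$ is odd. By \eqref{trace} and \eqref{dual}, the right sides are at most $C([b]+D)\|\zeta\|_{1,\e}$ in the first and third lines, and $C([p]+D)\|\zeta\|_{1,\e}$ in the second. The resolvents of Step 2 are coercive for $\|\cdot\|_{1,\e}$, so
\begin{equation}\label{dt}
\|\e\partial_tp^\flat\|_{1,\e}+\|\e\partial_tc^\flat\|_{1,\e}\lesssim[b]+D,\qquad \|\e\partial_tb^\flat\|_{1,\e}\lesssim[p]+D .
\end{equation}

\emph{Step 4. Estimate of $p$, $b$ and $c$.} By \eqref{res} and \eqref{dt} we may use in \eqref{test} the functions
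\[
\Psi_p=v\cdot\nabla p^\flat\sm,\qquad \Psi_b=\sA:\nabla b^\flat,\qquad \Psi_c=\tfrac25\sB\cdot\nabla c^\flat .
\]
We have $\langle\sA_{ij},v_kv_l\sm\rangle=\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\frac23\delta_{ij}\delta_{kl}$ and $\langle v_j\sB_i,\PP R\rangle=\frac52c\,\delta_{ij}$. It follows that
\[
(\PP R,v\cdot\nabla_x\Psi_m)=-[m]^2\qquad\text{for }m=p,b,c .
\]
On the boundary $\int\Psi_m\sm\,(v\cdot n)\,dv=0$, because $\partial_np^\flat=0$ and $\sA,\sB\perp\cN$. So only $r$ enters the boundary term, and \eqref{trace}, \eqref{res} give
\[
|(R^\perp,v\cdot\nabla_x\Psi_m)|+\Big|\int_\gamma R\Psi_m(v\cdot n)\Big|+\e^{-1}|(LR,\Psi_m)|+|(S,\Psi_m)|\lesssim D[m].
\]
Also $\e|(R,\Psi_m)|\lesssim E$, since $\e\|\nabla m^\flat\|\le\|m\|$. Finally, by \eqref{dual} and \eqref{dt},
\begin{align*}
\e|(R,\partial_t\Psi_p)|&=|(b,\e\nabla\partial_tp^\flat)|\lesssim[b]([b]+D),\\
\e|(R,\partial_t\Psi_b)|&=|(\Theta,\e\nabla\partial_tb^\flat)|\lesssim D([p]+D),\\
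\e|(R,\partial_t\Psi_c)|&=\tfrac25|(\Xi,\e\nabla\partial_tc^\flat)|\lesssim D([b]+D).
\end{align*}
Integrating \eqref{test} in time, we arrive at
\[
\int_0^t[p]^2\lesssim E+\int_0^t\big(D^2+[b]^2\big),\qquad \int_0^t\big([b]^2+[c]^2\big)\lesssim E+\int_0^t\big(D^2+D[p]\big).
\]
Hence $\int_0^t([p]^2+[b]^2+[c]^2)\lesssim E+\int_0^tD^2$. Now take
\[
R^\flat=\big(p^\flat-c^\flat+b^\flat\cdot v+\tfrac12c^\flat(|v|^2-3)\big)\sm .
\]
Since $\int p^\flat=\int p=\int c$, Poincar\'e's inequality and \eqref{res} give $\|R\|_Z\lesssim D+[p]+[b]+[c]$. Therefore
\begin{equation}\label{step4}
\int_0^t\|R\|_Z^2\lesssim E+\int_0^tD^2 .
\end{equation}

\emph{Step 5. The flux.} Extend $n$ to a $C^1$ field on $\overline\Omega$. As in \cite{Mi}, apply \eqref{G} with $\psi(r)=r^2$ and $\varphi=(v\cdot n)\jv^{-3}$. Since $|v\cdot\nabla_x\varphi|\lesssim\jv^{-1}$ and $\|YR\|_*\lesssim D$,
\[
\int_0^t|JR|_{\partial\Omega}^2\lesssim\int_0^t\!\!\int_\gamma R^2(v\cdot n)^2\jv^{-3}\lesssim E+\int_0^t\big(\|R\|_\sigma^2+D^2\big).
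\]
With \eqref{Z1}, \eqref{step1} and \eqref{step4}, this proves the estimate for $YR+\e^{-1}LR=S$.

\emph{Step 6. The terms with $f_1$.} The additional source $\Gamma(f_1,R)+\Gamma(R,f_1)$ is orthogonal to $\cN$. By Lemma \ref{tri} and \eqref{Z1}, its norm $\|\cdot\|_*$ is at most $CN\|R\|_\sigma\lesssim N(\|R\|_2+\e\|R\|_Z)$. The last term is absorbed for small $\e$. Since $N\in L^2(0,T)$, Gronwall's inequality completes the proof.
\end{proof}

\section{$L^2$--$L^\infty$ estimate}

\subsection{Local estimate}
We pass to the variables $\tau=t/\e^2$ and $y=x/\e\in\Omega_\e:=\e^{-1}\Omega$, in which $\e Y=\partial_\tau+v\cdot\nabla_y$. For $z_0=(\tau_0,y_0,v_0)$, let
\[
Q_r(z_0)=\{-r^2<\tau-\tau_0\le0,\ |y-y_0-(\tau-\tau_0)v_0|<r^3,\ |v-v_0|<r\}.
\]
The next lemma is the cited result after a Galilean change of variables and a dilation.

\begin{lemma}[Proposition 12 in \cite{GM}]\label{DG}
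Let $0<r\le1$. In $Q_r(z_0)$, let $A$ be a measurable symmetric matrix with eigenvalues in $[C_0^{-1},C_0]$, let $|B|\le C_0$, and let $s$ be bounded. Suppose that $0\le h\in L^\infty_\tau L^2_{y,v}\cap L^2_{\tau,y}H^1_v$ satisfies, in distributions,
\begin{equation}\label{sub}
(\partial_\tau+v\cdot\nabla_y)\psi(h)\le\nabla_v\cdot(A\nabla_v\psi(h))+B\cdot\nabla_v\psi(h)+s\psi'(h)
\end{equation}
for every $\psi\in C^2$ with $\psi',\psi''$ nonnegative and bounded. Then
\[
\|h\|_{L^\infty(Q_{r/2}(z_0))}\le C(C_0)\big(r^{-7}\|h\|_{L^2(Q_r(z_0))}+r^2\|s\|_\infty\big).
\]
\end{lemma}

\begin{lemma}\label{loc}
Let $\e\|g\|_\infty\le\delta_0$, and let $f\in X_t$ solve $\e Yf=\bar A_gf+s$, $f|_{\gamma_-}=q$, $f(0)=f_0$, with $s,q,f_0$ bounded. For $0<\eta<1$ there is $C_\eta$, independent of $\e$ and $t$, such that on $(0,t)$
\begin{align}
|f|&\le\|f_0\|_\infty+\|q\|_\infty+\eta\|s\|_\infty+C_\eta\Lambda_t(f)&&\text{for }|v|\le1/\eta,\label{loc1}\\
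|f|&\le\|f_0\|_\infty+\eta\|s\|_\infty+C_\eta\Lambda_t(f)&&\text{on }\gamma_+^\eta.\label{loc2}
\end{align}
\end{lemma}

\begin{proof}
Let $|v_0|\le2/\eta$, $\tau_0\le t/\e^2$ and $r\le\eta/4$. Then $|y-y_0|\le r$ in $Q_r(z_0)$. Let $k\ge\|f_0\|_\infty$ bound $|q|$ on the part of the incoming boundary that lies in $Q_r(z_0)$. Put $h=(f-k)_+$ where $\tau>0$ and $y\in\Omega_\e$, and $h=0$ elsewhere.

We claim that $h$ satisfies \eqref{sub} with $A=\sigma_G$, $B=-d_g$ and source $|s|$, these being extended by $I$, $0$ and $0$. Given $\psi$, the function $\tilde\psi(f)=\psi((f-k)_+)-\psi(0)$ is convex, nondecreasing and zero for $f\le k$. Approximate it by $C^2$ functions with the same properties, and apply \eqref{G} with a nonnegative test function supported in $Q_r(z_0)$. The initial and incoming terms vanish. The outgoing term, the term $\tilde\psi''\sigma_G\nabla_vf\cdot\nabla_vf$ and the term $\lambda_gf\tilde\psi'(f)$ are nonnegative and can be dropped. Passing to the limit proves the claim.

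By \eqref{coef}, the constant $C_0$ depends only on $\eta$. Also $\|h\|_{L^2(Q_r(z_0))}\le C_\eta\Lambda_t(f)$. We fix $r=r(\eta)$ with $C(C_0)r^2\le\eta$ and argue in the same way for $-f$. This gives
\begin{equation}\label{loc3}
|f|\le k+\eta\|s\|_\infty+C_\eta\Lambda_t(f)\quad\text{in }Q_{r/2}(z_0).
\end{equation}
The choice $k=\|f_0\|_\infty+\|q\|_\infty$ proves \eqref{loc1}.

Suppose next that $(y_0,v_0)$ is within distance $r$ of a point of the rescaled set $\gamma_+^\eta$. The normal of $\Omega_\e$ is Lipschitz uniformly in $\e\le1$. So at all boundary points of $\Omega_\e\times\R^3$ met by $Q_r(z_0)$ we have $v\cdot n\ge\eta-Cr/\eta$, which is positive after decreasing $r(\eta)$. Thus \eqref{loc3} holds with $k=\|f_0\|_\infty$, and $|f|$ is bounded by the right side $k'$ of \eqref{loc2} in a neighborhood of $\gamma_+^\eta$. To transfer this to the trace, apply \eqref{G} with a test function supported in that neighborhood and a function $\psi$ that vanishes on $[-k',k']$ and is positive elsewhere. Only the boundary term remains, so it is zero.
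\end{proof}

\subsection{$L^2$--$L^\infty$ estimate for \eqref{lin}}
Let $\omega=(u_w\cdot v+\frac12\theta_w(|v|^2-4))\sm$. Taylor expansion of $M_w$ in $\e$ shows that
\begin{equation}\label{omega}
|\partial_t^j\omega_\e|+\e^{-1}|\partial_t^j(\omega_\e-\omega)|\lesssim N(t)\mu^{1/4}\qquad(j=0,1).
\end{equation}
Since $\int_{v\cdot n<0}M_w|v\cdot n|\,dv=1$ for every $\e$, both $\omega_\e$ and $\omega$ have zero flux.

\begin{proof}[Proof of Theorem \ref{Linf}]
Lemma \ref{diffuse} applies with $\mathcal K=\bar K$, $\varpi=\sm+\e\omega_\e$, $q=\omega_\e$ and $S=0$. It gives existence and uniqueness. We estimate the iterates \eqref{iter}, taking all suprema over $(0,t)$. Set
\[
\alpha_j=\|Jf^j\|_\infty,\qquad \vartheta_j=\|\jv\bar Kf^j\|_\infty,\qquad k_0=1+\|f_0\|_\infty .
\]
Since $\lambda_g\gtrsim\jv^{-1}$, the maximum principle of Lemma \ref{inflow} gives
\begin{equation}\label{mp}
\|f^{j+1}\|_\infty+\|f^{j+1}\|_{L^\infty(\gamma_+)}\lesssim k_0+\alpha_j+\vartheta_j .
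\end{equation}
In particular, all these quantities are finite. By the definition of $J$ and by \eqref{K},
\begin{align*}
\alpha_{j+1}&\lesssim\|f^{j+1}\|_{L^\infty(\gamma_+^\eta)}+\eta\|f^{j+1}\|_{L^\infty(\gamma_+)},\\
\vartheta_{j+1}&\lesssim\|f^{j+1}\|_{L^\infty(|v|\le1/\eta)}+\eta\|f^{j+1}\|_\infty .
\end{align*}
We insert \eqref{mp} and Lemma \ref{loc}. With $C_1$ independent of $\eta$ and $e_j=C_\eta(k_0+\Lambda_t(f^{j+1}))$,
\[
\alpha_{j+1}\le C_1\eta(\alpha_j+\vartheta_j)+e_j,\qquad \vartheta_{j+1}\le C_1\alpha_j+C_1\eta\vartheta_j+e_j .
\]
For a small fixed $\eta$, the quantity $U_j=\vartheta_j+4C_1\alpha_j$ therefore satisfies $U_{j+1}\le\frac12U_j+Ce_j$. Since $f^j\to f$ in $C([0,t];L^2)$, we have $\Lambda_t(f^j)\to\Lambda_t(f)$. Hence $\limsup_jU_j\lesssim k_0+\Lambda_t(f)$, and the theorem follows from \eqref{mp}.
\end{proof}

\section{Approximate solution}

\subsection{Interior expansion}
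The second-order term is the classical one \cite{BGL,DEL}, with its macroscopic part adapted to the wall. Since $\int_\Omega\rho\,dx=0$, we can solve $\Delta\Phi=-\partial_t\rho$ with $\partial_n\Phi=0$. Let $\rho_2$ be $\mathfrak p+\frac13|u|^2$ minus its mean over $\Omega$, and define
\[
f_2=\Big(\frac{f_1^2}{2\sm}\Big)^\perp-\hat\sA:\nabla u-\hat\sB\cdot\nabla\theta+(\rho_2+v\cdot\nabla\Phi)\sm .
\]
By Lemma \ref{burnett} and Schauder estimates for $\Phi$,
\begin{equation}\label{f2}
\sup_x\big(|h|_\sigma+|\jv^{3/2}h|_2\big)\lesssim N(t)\qquad\text{for }h=f_2,\ \partial_tf_2,\ \nabla_xf_2 .
\end{equation}

\begin{lemma}\label{hilbert}
If $f$ solves \eqref{eq}, \eqref{bc}, then $W=f-f_1$ and $V=W-\e f_2$ satisfy
\begin{equation}\label{V}
\cL V=\Gamma(W,W)-S_\e,\qquad V|_{\gamma_-}=\sm JV+\e\omega_\e JV+\e q_\e .
\end{equation}
Here $S_\e$ and $q_\e$ do not depend on $f$, $q_\e$ has zero flux, $(S_\e,\sm)=0$, and
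\begin{equation}\label{resid}
\e^{-1}\|S_\e^\perp\|_*+\e^{-2}\|\PP S_\e\|_2+|q_\e|_{\gamma_-}+|\partial_tq_\e|_{\gamma_-}\lesssim N(t).
\end{equation}
\end{lemma}

\begin{proof}
Since $\nabla\cdot u=0$ and $\nabla(\rho+\theta)=0$, we have $v\cdot\nabla_xf_1=\sA:\nabla u+\sB\cdot\nabla\theta$. For small $s$ the function $M_s=\mu\exp(sf_1/\sm)$ is a Maxwellian. Differentiating $Q(M_s,M_s)=0$ twice at $s=0$ gives $\Gamma(f_1,f_1)=L(f_1^2/2\sm)$. Thus $Lf_2=\Gamma(f_1,f_1)-v\cdot\nabla_xf_1$, and the equation in \eqref{V} holds with
\[
S_\e=\e\big\{\partial_tf_1+v\cdot\nabla_xf_2-\Gamma(f_1,f_2)-\Gamma(f_2,f_1)\big\}+\e^2\partial_tf_2 .
\]
By orthogonal invariance, $\langle\hat\sA,\sB\rangle=\langle\hat\sB,\sA\rangle=0$ and
\[
\langle\hat\sA_{ij},\sA_{kl}\rangle=\nu\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\qquad \langle\hat\sB_i,\sB_j\rangle=\tfrac52\kappa\delta_{ij}.
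\]
Computing the Gaussian moments of $f_1^2$, we get
\begin{equation}\label{mom}
\langle f_2,\sA\rangle=u\otimes u-\tfrac13|u|^2I-\nu(\nabla u+\nabla u^T),\qquad \langle f_2,\sB\rangle=\tfrac52(\theta u-\kappa\nabla\theta).
\end{equation}
The products of $\partial_tf_1+v\cdot\nabla_xf_2$ with $\sm$, $v\sm$ and $\frac12(|v|^2-5)\sm$ are therefore
\[
\partial_t\rho+\Delta\Phi,\qquad \partial_tu+u\cdot\nabla u+\nabla\mathfrak p-\nu\Delta u,\qquad \tfrac52(\partial_t\theta+u\cdot\nabla\theta-\kappa\Delta\theta)-\bar\theta'.
\]
All three vanish. Hence $\PP S_\e=\e^2\partial_t(\rho_2+v\cdot\nabla\Phi)\sm$ and $(S_\e,\sm)=0$.

On the wall, $Jf_1=\rho+\frac12\theta_w$ and $f_1=\sm Jf_1+\omega$. Subtracting this from \eqref{bc} gives the boundary condition in \eqref{V} with
\[
q_\e=\e^{-1}(\omega_\e-\omega)+\omega_\e J(f_1+\e f_2)+(\sm Jf_2-f_2).
\]
The last bracket has zero flux because $\langle f_2,(v\cdot n)\sm\rangle=\partial_n\Phi=0$. Finally, \eqref{resid} follows from \eqref{omega}, \eqref{f2} and Lemma \ref{tri}.
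\end{proof}

\subsection{Boundary corrector}
Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,\frac12]$ and $\chi=1$ on $[1,\infty)$. By Lemma \ref{diffuse} with $g=f_1$ and $\mathcal K=\bar K+\e\Gamma(\cdot,f_1)$, there is a unique weak solution of
\[
\cL R_1=0,\qquad R_1|_{\gamma_-}=\sm JR_1+\e\chi(t/\e)q_\e,\qquad R_1(0)=0 .
\]

\begin{lemma}\label{corr}
For $t<T$ we have $\cE_t(R_1)\lesssim\e$ and $\|R_1(t)\|_Z\lesssim\e^{1/4}$.
\end{lemma}

\begin{proof}
The first bound follows from Theorem \ref{L2} and \eqref{resid}. By uniqueness, $R_1=0$ for $t\le\e/2$. For $0<h<\e/2$, the difference quotient $D_hR_1(t)=h^{-1}(R_1(t+h)-R_1(t))$ therefore vanishes at $t=0$. It solves
\[
\cL D_hR_1=\Gamma(D_hf_1,R_1(t+h))+\Gamma(R_1(t+h),D_hf_1),
\]
with the zero flux boundary datum $D_h(\e\chi(t/\e)q_\e)$. The source is orthogonal to $\cN$, and its norm $\|\cdot\|_*$ is at most $C\|R_1(t+h)\|_Z$. Moreover,
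\[
\e^{-1}\int_0^T\big|\partial_t(\e\chi(t/\e)q_\e)\big|_{\gamma_-}^2dt\lesssim\e^{-1}\int_0^{\min(\e,T)}N^2dt+\e\int_0^TN^2dt\lesssim1 .
\]
Applying Theorem \ref{L2} and letting $h\to0$, we find $\int_0^T\|\partial_tR_1\|_Z^2\,dt\lesssim1$. Consequently
\[
\|R_1(t)\|_Z^2\le2\int_0^t\|R_1\|_Z\|\partial_tR_1\|_Z\,ds\lesssim\e^{1/2}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $\mathcal Tg=\max(-\delta_0/\e,\min(g,\delta_0/\e))$. We first solve a truncated problem, and then show that the truncation is never active.

\begin{lemma}\label{trunc}
For $f_0\in L^2\cap L^\infty$, problem \eqref{lin}, \eqref{bc} with $g=\mathcal Tf$ has a weak solution on $[0,T)$.
\end{lemma}

\begin{proof}
Fix $T'<T$. Let $\mathcal B$ be the space of functions with $\int_0^{T'}\|g\|_{2,w}^2dt<\infty$. Map $g\in\mathcal B$ to the solution $f$ of \eqref{lin}, \eqref{bc} with coefficient $\mathcal Tg$. By Lemma \ref{diffuse} and Theorem \ref{Linf}, the image is bounded in $X_{T'}\cap L^\infty$, with bounds that may depend on $\e$ and $T'$. By Lemma \ref{tri}, $Yf$ is bounded in $L^2_{t,x}H_\sigma^*$.

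A family with $f$ bounded in $L^2_{t,x}H^1_v$ and $Yf$ bounded in $L^2_{t,x}H^{-1}_v$, both locally, is precompact in $L^2_{\rm loc}$ in the interior \cite[Theorem 1.3]{Bo}. In view of the $L^\infty$ bound, the image is precompact in $\mathcal B$.

If $g_j\to g$ in $\mathcal B$, the difference $f_j-f$ of the images solves the linear problem with coefficient $\mathcal Tg_j$, zero data, and source $\Gamma(\mathcal Tg_j-\mathcal Tg,f)$. This source tends to zero in $L^2_{t,x}H_\sigma^*$ by Lemma \ref{tri} and dominated convergence. So the map is continuous, and Schauder's theorem gives a fixed point. Since $f(T')\in L^2\cap L^\infty$, we can restart at $T'$ and exhaust $[0,T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Proof of (1).} Let $f$ be any solution of the truncated problem. Define $R$ and $y$ by
\[
f=f_1+\e f_2+R_1+R,\qquad y(t)=\delta+\e^{1/4}+\e^{-1/2}\cE_t(R)^{1/2}.
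\]
The function $y$ is continuous and nondecreasing. By \eqref{data}, $(R(0),\sm)=0$ and $\|R(0)\|_2\le\delta\sqrt\e+C\e$, so $y(0)\lesssim\delta+\e^{1/4}$.

\emph{Step 1. $L^\infty$ bound.} We have $\Lambda_t(f_1+\e f_2)\lesssim1$ and $\Lambda_t(R)\le\e^{-3/2}\cE_t(R)^{1/2}$. By Lemmas \ref{Z} and \ref{corr}, $\Lambda_t(R_1)\lesssim\e^{-1/4}$. Theorem \ref{Linf} gives
\begin{equation}\label{sup}
\e\|f(t)\|_\infty\le C_2\,y(t).
\end{equation}
Let $y_*\le\min(1,\delta_0/C_2)$ be a small constant, and suppose that $y(t)\le y_*$. Then $\mathcal Tf=f$ on $[0,t]$, so $f$ solves \eqref{eq} there. By Lemma \ref{hilbert}, with $W=f-f_1$,
\begin{equation}\label{R}
\begin{aligned}
\cL R&=\Gamma(W,W)-S_\e,\\
R|_{\gamma_-}&=\sm JR+\e\omega_\e J(R_1+R)+\e(1-\chi(t/\e))q_\e .
\end{aligned}
\end{equation}

\emph{Step 2. The nonlinear term.} Fix a time in $[0,t]$. By \eqref{sup}, $\e\|W\|_{\infty,w}\lesssim y$. By Lemma \ref{corr} we can write $R_1=R_1^\flat+R_1^\sharp$ with $\|R_1^\flat\|_{3,w}\lesssim\e^{1/4}$ and $\|R_1^\sharp\|_\sigma\lesssim\e^{5/4}$. Then $W'=W-R_1^\flat=\e f_2+R_1^\sharp+R$ satisfies $\|W'\|_{2,w}\lesssim\sqrt\e\,y$. At each $x$, either $|W|_w\le2|R_1^\flat|_w$ or $|W|_w\le2|W'|_w$. Hence
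\[
\|W\|_{3,w}^3\lesssim\|R_1^\flat\|_{3,w}^3+\|W\|_{\infty,w}\|W'\|_{2,w}^2\lesssim y^3 .
\]
Write $\Gamma(W,W)=\e\Gamma(W,f_2)+\Gamma(W,R_1+R)$. Lemma \ref{tri}, \eqref{f2} and \eqref{Z2} give
\begin{equation}\label{nl}
\|\Gamma(W,W)\|_*\lesssim\e N+y\big(\|R_1\|_Z+\|R\|_Z\big).
\end{equation}

\emph{Step 3. Closing the estimate.} Since $\PP\Gamma(W,W)=0$, and the boundary terms in \eqref{R} have zero flux, Theorem \ref{L2} applies. The term $\e(1-\chi)q_\e$ is supported in $t\le\e$, so it contributes $O(\e^2)$. Using \eqref{resid} and \eqref{nl}, we obtain
\[
\cE_t(R)\lesssim\delta^2\e+\e^2+\int_0^ty^2\big(\|R_1\|_Z^2+\|R\|_Z^2\big)ds+\e\int_0^t\big(|JR_1|_{\partial\Omega}^2+|JR|_{\partial\Omega}^2\big)ds .
\]
The terms with $R$ on the right are at most $C(y_*^2+\e)\cE_t(R)$. We fix $y_*$ so small that they can be absorbed for small $\e$. By Lemma \ref{corr}, the term with $JR_1$ is $O(\e^2)$. Dividing by $\e$, we get
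\[
y(t)^2\lesssim\delta^2+\e^{1/2}+\int_0^ty(s)^2\,\e^{-1}\|R_1(s)\|_Z^2\,ds .
\]
Since $\e^{-1}\int_0^T\|R_1\|_Z^2\,ds\lesssim1$, Gronwall's inequality gives $y(t)\le C_3(\delta+\e^{1/4})$ as long as $y\le y_*$. Choose $\delta_*$ and $\e_*$ so small that this bound and $y(0)$ are less than $y_*/2$. By continuity the bound holds on all of $[0,T)$. Thus $f$ solves \eqref{eq}, \eqref{bc}, and \eqref{rate} follows from \eqref{sup}, \eqref{f2} and Lemma \ref{corr}.

\textbf{Proof of (2).} We have $\e^{-1}f^\perp-f_2^\perp=\e^{-1}(R_1+R)^\perp$. By \eqref{Z1},
\[
\int_0^T\|\e^{-1}f^\perp-f_2^\perp\|_\sigma^2\,dt\lesssim\int_0^T\|R_1+R\|_Z^2\,dt\lesssim\e .
\]
Pairing with $\sA$ and $\sB$ and using \eqref{mom} gives \eqref{laws}.

\textbf{Proof of (3).} By \eqref{local} and \eqref{bc}, the function $h=F/\sm=\sm+\e f$ solves
\[
Yh=\e^{-1}(\bar A_fh+M\mu^{1/4}h),\qquad h|_{\gamma_-}=\varpi Jh,\qquad \varpi=(2\pi\mu)^{-1/2}M_w>0 .
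\]
By Lemma \ref{diffuse}, $h$ is the limit of the iterates \eqref{iter} with $\mathcal K=M\mu^{1/4}$. If $h(0)\ge0$, then each iterate and its outgoing trace are nonnegative, by induction and Lemma \ref{inflow} with $k=0$. Hence $F\ge0$.
\end{proof}

\end{document}
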